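\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\Oh}{\mathcal O}
\newcommand{\U}{\mathcal U}
\newcommand{\de}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\fe}{\mathfrak e}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Log}{\operatorname{Log}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Loewner PDE and Stein manifolds]{The Loewner PDE and the realization of Stein manifolds as domains in $\C^n$}
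\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every complete hyperbolic domain of $\C^n$, $n\geq3$, the Loewner PDE has a univalent solution with values in $\C^n$. This follows from a uniformization theorem: for $n\geq3$, the only obstruction for a Stein $n$-manifold to be biholomorphic to a domain in $\C^n$ is differential topological.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{BCM} Bracci, Contreras and D\'{\i}az-Madrigal related evolution families and Herglotz vector fields on a complete hyperbolic manifold $D$. Their regularity assumption on the Kobayashi distance was later removed in \cite{AB}. The third object of the theory, and the one which produces univalent maps, is a solution of the {\sl Loewner PDE}
\begin{equation}\label{PDE}
\frac{\de f_t}{\de t}(z)=-(df_t)_z\,G(z,t)\qquad\hbox{a.e. } t\geq0,\ z\in D.
\end{equation}
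Arosio, Bracci, Hamada and Kohr \cite{ABHK} solved \eqref{PDE} with values in an abstract manifold, the {\sl Loewner range}. The main remaining problem, as stated in \cite{ABW}, is whether for a complete hyperbolic domain $D\subset\C^n$ there is always a univalent solution with values in $\C^n$.

Arosio, Bracci and Wold \cite{ABW} proved this for starlike domains. Spirallike domains were treated in \cite{Ha,CG}. Recently Gorai and Paul \cite{GP} covered the domains which are biholomorphic to Runge subdomains of $\C^n$, or of a Stein domain of $\C^n$ with the density property. All these proofs approximate by automorphisms, and need the Runge property to do so. In general one cannot work with Runge domains of $\C^n$:

\begin{example}
Let $D$ be the unit ball of $\C^n$ minus the coordinate hyperplanes. It is complete hyperbolic, and $G(z,t)=-z$ is a Herglotz vector field on it. Every Loewner range of $D$ has the homotopy type of $D$, that is, of an $n$-torus. By Serre's theorem on the cohomology of Runge domains, neither $D$ nor any of its ranges is biholomorphic to a Runge domain.
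\end{example}

In this paper we solve the problem for all domains in all dimensions $n\geq3$. To do so we determine which Stein manifolds of these dimensions are domains in $\C^n$.

We first fix the terminology. A {\sl Herglotz vector field of order} $d\in[1,\infty]$ is a vector field $G(z,t)$ which is holomorphic in $z$, measurable in $t$, bounded locally uniformly in $z$ by an $L^d_{\rm loc}$ function of $t$, and such that $G(\cdot,t)$ is semicomplete for a.e.\ $t$. A {\sl Loewner chain of order} $d$ is a family of univalent maps $f_t$ with increasing images, such that the distance from $f_s$ to $f_t$ is bounded, locally uniformly in $z$, by the integral over $[s,t]$ of an $L^d_{\rm loc}$ function.

\begin{definition}
Let $X$ be a complex $n$-manifold. A {\sl formal embedding} of $X$ is a smooth embedding $\phi:X\to\C^n$, not necessarily proper, together with a homotopy of real bundle isomorphisms $A_t:TX\to X\times\C^n$ such that $A_0=d\phi$ and $A_1$ is complex linear. A {\sl formal isotopy} is a continuous path of formal embeddings.
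\end{definition}

An injective holomorphic map is a formal embedding, with the constant homotopy. Our main results are the following.

\begin{theorem}\label{main}
Let $D\subset\C^n$, $n\geq3$, be a complete hyperbolic domain or, more generally, a complete hyperbolic Stein $n$-manifold which has a formal embedding. For every Herglotz vector field $G$ of order $d$ on $D$ there exists a Loewner chain $(f_t:D\to\C^n)$ of order $d$ which solves \eqref{PDE}.
\end{theorem}

\begin{theorem}\label{unif}
A Stein manifold $X$ of dimension $n\geq3$ is biholomorphic to a domain in $\C^n$ if and only if it has a formal embedding. The domain can be chosen so that its intersection with every hyperplane $\{z_n=b\}$ is Runge in that hyperplane.
\end{theorem}

\begin{corollary}\label{contr}
Every contractible Stein manifold of dimension $n\geq3$ is biholomorphic to a domain of holomorphy in $\C^n$.
\end{corollary}

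Theorem \ref{unif} is the analogue of Koebe's theorem that a topologically planar open Riemann surface is a plane domain. No finiteness is assumed on $X$. The closest earlier result known to us is due to Eliashberg (see \cite{CE}), and gives embeddings after a deformation of the complex structure. Here the complex structure is fixed. The recent preprint \cite{Imm}, which we do not use, gives local biholomorphisms $X\to\C^n$ for parallelizable $X$. Our proofs do not work for $n=2$, and we leave that case open.

The idea is to require polynomial convexity only of the slices $\{z_n=b\}$ of the image. In order to extend such an embedding across a cap, we first modify it so that the leaves of the face of the cap lie in slices (Proposition \ref{flat}). Then we extend it slice by slice (Proposition \ref{fibre}).

Several ideas are borrowed. The scheme of bumps, gluing and critical levels is Forstneri\v c's \cite{F2}. Choosing some coordinates first and then separating their fibres goes back to Eliashberg and Gromov \cite{EG}. Shears by high powers are familiar from the construction of Fatou--Bieberbach domains, as in \cite{Ste}. The steering argument in Section \ref{secflat} is modelled on Blackwell's approachability theorem \cite{Bl}. Families of basins avoiding a polynomially convex set were used in \cite{Kus,FW}. Lemma \ref{generic} is a version with parameters of the generic polynomial convexity theorems of \cite{FR,LW}.

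\section{Admissible embeddings, gauges and tongues}

Until Section \ref{secloew}, $X$ is a Stein manifold of dimension $n\geq3$ with a fixed Riemannian distance, $m=n-1$, and $\B$ is the open unit ball of $\C^m$. Unless otherwise qualified, an {\sl embedding} is an injective holomorphic map between manifolds of the same dimension. A compact set $E$ is {\sl $\Oh$-convex} if it equals its holomorphic hull $\widehat E$. The word {\sl convex} alone has its affine meaning. The following facts are standard; the first is immediate from the Oka--Weil theorem.

\begin{lemma}\label{hull}
Let $E$ be a compact subset of a Stein manifold.
\begin{enumerate}
\item If $\psi$ is a holomorphic map from a neighborhood of $\widehat E$ to a Stein manifold, possibly disconnected, then $\psi(\widehat E)\subset\widehat{\psi(E)}$.
\item If $u$ is continuous and plurisubharmonic near $\widehat E$, then $\max_{\widehat E}u=\max_Eu$.
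\item $\widehat E$ has a basis of $\Oh$-convex neighborhoods, so it depends upper semicontinuously on $E$.
\item A compact subset of $\C^m\times i\R$ with polynomially convex fibres is polynomially convex.
\end{enumerate}
\end{lemma}

We often use (1) as follows. If $\Phi$ is an embedding of $U$, the set $A\subset U$ is $\Oh$-convex, and the hull of $\Phi(A)$ lies in $\Phi(U)$, then $\Phi(A)$ is $\Oh$-convex.

For a compact set $P\subset\C^m\times\C$ let $P_b=\{z:(z,b)\in P\}$ and $P^\wedge=\bigcup_b\widehat{P_b}\times\{b\}$. By (3), $P^\wedge$ is compact and depends upper semicontinuously on $P$. We call $P$ {\sl slice convex} if $P=P^\wedge$.

\begin{definition}
Let $K\subset X$ be $\Oh$-convex. A map $F=(f,\xi)$ with values in $\C^m\times\C$ is {\sl admissible on} $K$ if it is an embedding near $K$ and $F(K)$ is slice convex.
\end{definition}

\begin{lemma}\label{adm}
Let $F$ be admissible on $K$.
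\begin{enumerate}
\item Every holomorphic map close enough to $F$ on a given neighborhood of $K$ is admissible on all sufficiently small $\Oh$-convex neighborhoods of $K$.
\item If $\Phi$ is an embedding near an $\Oh$-convex set $A$, and $\Phi(A)\subset K$ is $\Oh$-convex, then $F\circ\Phi$ is admissible on $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the hulls of the slices are close to $F(K)$, and in (2) they lie in $F(K)$. Apply Lemma \ref{hull}(1) to the inverse of the perturbed map, respectively to $F^{-1}$.
\end{proof}

We shall use two known theorems. The first is \cite[Theorem 4.1]{F2}.

\begin{theorem}\label{split}
Let $A,B\subset X$ be compact, with $A\cup B$ $\Oh$-convex and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. If $\gamma$ is an embedding close enough to the identity on a given neighborhood of $A\cap B$, then $\gamma\circ\alpha=\beta$ near $A\cap B$. Here $\alpha$ and $\beta$ are embeddings of fixed neighborhoods of $A$ and $B$ which tend to the identity when $\gamma$ does. If $\gamma$ preserves a holomorphic function without critical points defined near $A\cup B$, then $\alpha$ and $\beta$ can be chosen to preserve it.
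\end{theorem}

A map of the form $\Gamma(z,\zeta)=(\Gamma_\zeta(z),\zeta)$ is called {\sl fibred}. The second theorem is the Anders\'en--Lempert theorem with a parameter (\cite{Ku}, \cite[Corollary 3.6]{F2}), which needs $m\geq2$.

\begin{theorem}\label{AL}
Let $\Gamma^t$, $0\leq t\leq1$, be a piecewise smooth isotopy of fibred embeddings of a neighborhood of a compact set $E\subset\C^m\times\C$. Suppose that $\Gamma^0$ is the identity and all $\Gamma^t(E)$ are polynomially convex. Then, on some neighborhood of $E$, $\Gamma^1$ is a uniform limit of fibred automorphisms of $\C^m\times\C$.
\end{theorem}

The conclusion holds on a neighborhood because, by Lemma \ref{hull}, the hypothesis passes to a small polynomially convex neighborhood of $E$.

\begin{definition}
A {\sl gauge} on a compact set $M\subset X$ is a holomorphic function $h$ on an open set $V\subset X$ such that $\{y\in M\cap V:|h(y)|\geq e^{-s}\}$ is compact for some $s>0$. We call $\log|h|$ the {\sl height}, and regard points outside $V$ as having height less than $-s$. The sets $M^{\leq c}$, $M^{[a,b]}$, etc., consist of the points of $M$ with the indicated heights. The set $M^0$ of points of height $0$ is the {\sl face}.

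A {\sl tongue} on $M$ is an embedding $\sigma=(z,\zeta):V\to\C^m\times\C$ such that $e^\zeta$ is a gauge. Its {\sl leaves} are the level sets of $\zeta$ in $M$.
\end{definition}

The number $s$ may be decreased at will. After shrinking $V$, the function $\max\{\log|h|,-s\}$ extends by $-s$ to a plurisubharmonic function near $M$. Hence $h$ is also a gauge on small compact neighborhoods of $M$. If $M$ is $\Oh$-convex, so is $M^{\leq c}$ for $c>-s$.

\begin{definition}
Let $L=\{\rho\leq0\}$, where $\rho$ is a smooth strongly plurisubharmonic exhaustion of $X$. A tongue $\sigma$ on $L$ is {\sl convex} if, for some $s>0$, there is a smooth function $r$ on $\C^m\times\{\Re\zeta>-s\}$, with positive definite real Hessian in $z$, such that
\[
\{r\leq0\}=\sigma(L^{>-s}),\qquad r\circ\sigma=\rho\ \hbox{ near }L^{>-s}.
\]
It is a {\sl cap} if moreover $r$ is the restriction of a strongly convex function on $\C^n$.
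\end{definition}

\section{From caps to flat faces}\label{secflat}

In this section we bring the leaves of a face into the slices.

\begin{proposition}\label{flat}
Let $\sigma$ be a cap on $L=\{\rho\leq0\}$, let $K\subset L^{<0}$ be compact, and let $F$ be admissible on $L^{\leq0}$. Then there exist a convex tongue $\sigma'=(z',\omega)$ on $L$, an entire function $\psi$, and a map $F'=(f',\xi')$ arbitrarily close to $F$ on $K$, such that, with heights taken with respect to $\sigma'$,
\begin{enumerate}
\item $K\subset L^{<0}$ and $F'$ is admissible on $L^{\leq0}$;
\item $\xi'=\psi\circ\omega$ near $L^0$, and $\psi$ has no critical point on $\omega(L^{\geq0})$.
\end{enumerate}
\end{proposition}

We keep $L$ and $K$ fixed. We need two lemmas, the first of which produces new tongues.

\begin{lemma}\label{reslice}
Let $\U'\Subset\U\Subset\C^n$ be open, $p\in\Oh(\C^n)$, $p_0\in\Oh(\C)$ and $0<c\leq1$. Suppose that $|p-p_0(\zeta)|\leq\vartheta<1$ on $\U\cap\{\Re\zeta\leq s\}$ for some $s>0$. Fix $\vartheta<\vartheta'<\vartheta''<1$ and a compact set $E\subset\U'$, and put $\tau=p-p_0(\zeta)+ce^{N\zeta}$. For all large $N$ there is an embedding $\Psi(z,\omega)=(z,\zeta(z,\omega))$ of $\U'\cap\{|e^{N\omega}|>\vartheta'\}$ such that
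\begin{equation}\label{rel}
\begin{gathered}
p(z,\zeta)+ce^{N\zeta}=p_0(\omega)+e^{N\omega},\\
|\zeta-\omega|\leq C/N,\qquad|\Im(\zeta-\omega)|<\pi/2N,
\end{gathered}
\end{equation}
with $C$ independent of $N$. Its image contains $E\cap\{|\tau|\geq\vartheta''\}$.
\end{lemma}

\begin{proof}
Fix $\vartheta/\vartheta'<\vartheta_1<1$ and put $u=(p(z,\zeta)-p_0(\omega))e^{-N\omega}$. For any given $C$ and large $N$, we have $|u|\leq\vartheta_1$ whenever $(z,\omega)$ is in the stated domain and $|\zeta-\omega|\leq C/N$. This follows from the hypothesis if $\Re\omega\leq s/2$, and from the smallness of $e^{-N\omega}$ otherwise. Hence, for a suitable $C$,
\[
\zeta\mapsto\omega+\frac1N\Log\frac{1-u}{c}
\]
maps the disc $|\zeta-\omega|\leq C/N$ into itself, with derivative $O(1/N)$. Its fixed point is holomorphic in $(z,\omega)$ and satisfies \eqref{rel}.

Suppose that $\omega_1,\omega_2$ give the same $(z,\zeta)$. Then $N(\omega_1-\omega_2)$ is bounded and has imaginary part in $(-\pi,\pi)$. So $|e^{N\omega_1}-e^{N\omega_2}|\geq c_1N|\omega_1-\omega_2|$ for a constant $c_1>0$. The left side equals $|p_0(\omega_1)-p_0(\omega_2)|$, whence $\omega_1=\omega_2$ for large $N$.

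Finally let $(z,\zeta)\in E$ and $|\tau|\geq\vartheta''$. Then $u_0=(p-p_0(\zeta))/\tau$ satisfies $|u_0|\leq\vartheta/\vartheta''$, and $\omega_0=\zeta-\frac1N\Log\frac{1-u_0}c$ satisfies $e^{N\omega_0}=\tau$. By Rouch\'e's theorem the equation in \eqref{rel} has a solution $\omega=\omega_0+O(N^{-2})$, and $\zeta$ is the fixed point attached to $(z,\omega)$.
\end{proof}

\begin{remark}\label{newtongue}
Let $\sigma$ be a tongue on $M$ with $\sigma(M^{\geq0})\subset\Int E$. Then $\Psi^{-1}\circ\sigma$ is a tongue on $M$ for large $N$. Indeed, the part of $M$ where $|e^{N\omega}|\geq\vartheta''$ has old height at least $-O(1/N)$, and $\Psi$ is close to the identity, so this part is compact. By \eqref{rel}, $\tau=e^{N\omega}+O(1/N)$. Thus the points of the old tongue with negative new height satisfy $|\tau|<1+O(1/N)$, and have old height at most $O(1/N)$. If $p_0=0$ they satisfy $|\tau|<1$.
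\end{remark}

\begin{definition}
A {\sl configuration} $(\sigma,\Phi,M,h)$ consists of a convex tongue $\sigma=(z,\zeta)$ on $L$ with $K\subset L^{<0}$, an $\Oh$-convex set $M\subset X$ with a gauge $h$, and an embedding $\Phi$ of a neighborhood of $L^{\leq0}$ into $X$, such that
\begin{enumerate}
\item $\Phi(L^{\leq0})$ is $\Oh$-convex and contained in $\Int M$;
\item $h\circ\Phi=e^\zeta$ near $L^0$, and $\Phi(L^{<0})\subset M^{<0}$.
\end{enumerate}
\end{definition}

The second lemma slides $\Phi$ along the level sets of $h$. For a holomorphic vector field $v$ and $\lambda\in\C$, we write $\theta_\lambda$ for the time-one map of $\lambda v$.

\begin{lemma}\label{move}
Let $(\sigma,\Phi,M,h)$ be a configuration. Let $g$ be a holomorphic function and $v$ a holomorphic vector field near $M^0$, with $vh=0$ and $vg=\delta$ for a constant $0<\delta\leq1$. Let $p_0$ be a polynomial and put $q=g\circ\Phi-p_0\circ\zeta$. Assume that $|q|<1$ on $L^0$, and that
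\[
S=\{\theta_{\tau-q(y)}(\Phi(y)):y\in L^0,\ |\tau|\leq1\}
\]
is well defined and contained in $\Int M$. Put $g_N=g+(1-\delta)h^N$.

Then $M^0$ has a neighborhood $O$ with the following property. For every $\ep>0$ and all large integers $N$ there are a convex tongue $\sigma'=(z',\omega)$ on $L$ and an embedding $\Phi'$ near the set $A$ of points of $L$ of new height $\leq0$, such that, if $A^0$ denotes the new face,
\begin{enumerate}
\item $K\subset A\setminus A^0$, $\Phi'$ is $\ep$-close to $\Phi$ on $K$, and $\Phi'(A)$ is $\Oh$-convex and contained in $\Int M$;
\item $g_N\circ\Phi'=p_0(\omega)+e^{N\omega}$ near $A^0$;
\item if $y\in A^0$ and $\omega(y)=it$, there is $y_0\in L^0$ with $|\zeta(y_0)-it|<\ep$ such that $\Phi'(y)$ is $\ep$-close to $\theta_{e^{iNt}-q(y_0)}(\Phi(y_0))$;
\item $\Phi'(A)$ lies within $\ep$ of $\Phi(L^{\leq0})\cup S$, and if $p_0=0$ then $|g_N|<1$ on $O\cap\Phi'(A\setminus A^0)$;
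\item if $h=e^w$ and $w\circ\Phi=\zeta$ near $L^0$, then $|\Im(w\circ\Phi'-\omega)|<\pi/2N$ near $A^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Unless called new, heights refer to $\sigma$ and $h$.

{\bf 1.} {\sl Definition of $\Phi'$.} Choose $s>0$ and $\Oh$-convex sets $L_1,L_2$ with $L\subset\Int L_1$ and $L_1\subset\Int L_2$. Put $B=L_2^{[-4s,s]}$ and $M_1=M^{\leq2s}$. If $s$ and $L_2$ are small enough, the following hold.
\begin{itemize}
\item $K\subset L^{<-4s}$, and $g$ and $v$ are defined near $M_1^{\geq-4s}$.
\item $\Phi$ is an embedding near $L_2^{\leq s}$, and maps this set onto an $\Oh$-convex subset of $\Int M_1$.
\item Near $B$ we have $h\circ\Phi=e^\zeta$ and $|q|<1$. The other points of $L_2^{\leq s}$ are mapped to height less than $-4s$.
\item $g\circ\Phi\circ\sigma^{-1}$ is a uniform limit of polynomials near $\sigma(B)$.
\end{itemize}
The last condition can be met because $\sigma(L^0)$ is polynomially convex, by Lemma \ref{hull}(4). Choose an approximating polynomial $p$. We write $o(1)$ for quantities which become arbitrarily small when first $p$ is chosen well and then $N$ is taken large.

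Put $\Phi^*(y)=\theta_{\lambda_0(y)}(\Phi(y))$, where $\lambda_0=(p\circ\sigma-g\circ\Phi)/\delta$. This is an embedding near $B$, $o(1)$-close to $\Phi$, with $h\circ\Phi^*=e^\zeta$ and $g\circ\Phi^*=p\circ\sigma$. Let $\Theta$ be the time-one map of $h^Nv$. It is injective on its domain, preserves $h$, and satisfies $g\circ\Theta=g+\delta h^N$. Hence
\begin{equation}\label{gN}
g_N\circ\Theta\circ\Phi^*=p\circ\sigma+e^{N\zeta}.
\end{equation}
On a fixed neighborhood of $L_2^{[-3s,-s]}$ the map $\Theta\circ\Phi^*$ is $o(1)$-close to $\Phi$. Theorem \ref{split}, applied to $L_2^{\leq-s}$ and $L_2^{\geq-3s}$, gives $\alpha$ and $\beta$, $o(1)$-close to the identity, with $\Phi\circ\alpha=\Theta\circ\Phi^*\circ\beta$ near the intersection. We set
\[
\Phi'=\Phi\circ\alpha\ \hbox{ near }L_2^{\leq-s},\qquad
\Phi'=\Theta\circ\Phi^*\circ\beta\ \hbox{ near }L_2^{\geq-3s},
\]
the latter wherever it is defined.

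{\bf 2.} {\sl The new tongue.} Apply Lemma \ref{reslice}, with $c=1$, on small fixed neighborhoods of $\sigma(L^{\geq0})$, and put $\sigma'=\Psi^{-1}\circ\sigma\circ\beta$. This is a tongue by Remark \ref{newtongue}, which applies uniformly in $\beta$. By the Cauchy estimates in $z$, the function $\rho\circ(\sigma')^{-1}$ and its $z$-derivatives of order at most two are $o(1)$-close to those of $r$. Patch it with $r$ by a fixed cut-off function, supported in $\U'$ and equal to $1$ near $\sigma(L^{\geq0})$. The resulting function shows that $\sigma'$ is convex.

{\bf 3.} {\sl $\Phi'$ is an embedding near $A$, and {\rm(2)--(5)} hold.} Let $y\in A$ have height at least $-3s$, and put $y_1=\beta(y)$, $\lambda=e^{N\zeta(y_1)}$. By Remark \ref{newtongue}, $y_1$ has height at most $O(1/N)$ and $|\lambda+q(y_1)|\leq1+o(1)$. If $|\lambda|\leq1/N$, the trajectory defining $\Phi'(y)=\theta_\lambda(\Phi^*(y_1))$ stays within $o(1)$ of $\Phi(L^{\leq0})$. Otherwise $y_1$ has height $o(1)$, so it is $o(1)$-close to some $y_0\in L^0$, and the trajectory stays within $o(1)$ of $S$. Thus $\Phi'$ is defined near $A$, and all these trajectories lie in a fixed compact subset of $\Int M_1$.

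Each of the two formulas for $\Phi'$ is injective. Moreover, points of height $\leq-3s$ go to height $\leq-3s+o(1)$, and points of height $\geq-s$ go to height $\geq-s-o(1)$. So $\Phi'$ is an embedding near $A$.

Statement (2) follows from \eqref{gN} and \eqref{rel}. On $A^0$ we have $\lambda=e^{iNt}-q(y_0)+o(1)$, which gives (3). Statement (4) follows from the above and Remark \ref{newtongue}, with $O$ a neighborhood of $M^0$ on which the height lies in $(-s,s)$. For (5), note that $w\circ\Phi'=\zeta\circ\beta$ near $A^0$, and use \eqref{rel}. Of (1), only the $\Oh$-convexity remains to be proved.

{\bf 4.} {\sl $E=\Phi'(A)$ is $\Oh$-convex.} Cut off $h^Nv$ between the heights $-2s$ and $-s$, solve a $\bar\de$-equation on a fixed Stein neighborhood of $M_1$, and apply the Oka--Weil theorem. This gives a holomorphic vector field $v_N$ on $X$ such that, for some $c_0>0$ and on fixed neighborhoods,
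\[
v_N=h^Nv+O(e^{-c_0N})\ \hbox{ near }M_1^{\geq-4s},\qquad v_N=O(e^{-c_0N})\ \hbox{ near }M_1^{\leq-s}.
\]
Consider trajectories which start at height at most $O(1/N)$, for times $|t|\leq1$. Since $vh=0$, the flow of $v_N$ changes $h$ by $O(e^{-c_0N})$, and so changes the bounded quantity $h^N$ by $o(1)$. By Gronwall's lemma, the trajectories of $v_N$ and of $h^Nv$ are $o(1)$-close as long as one of them stays in $M_1$. Below height $-s$ the flow of $v_N$ is $o(1)$-close to the identity.

Let $\Upsilon_t$ be the flow of $-v_N$. By Step 3 and this comparison,
\begin{equation}\label{back}
\Upsilon_t(E)\subset M_1\quad(0\leq t\leq1),\qquad\Upsilon_1(E)\subset\Phi(L_1^{\leq s/2}).
\end{equation}
Both sets on the right are $\Oh$-convex. As long as $\Upsilon_t$ is defined on $\widehat E$, Lemma \ref{hull}(1) gives $\Upsilon_t(\widehat E)\subset M_1$. Since $M_1$ is compact, the flow is defined on $\widehat E$ up to $t=1$, and \eqref{back} holds for $\widehat E$. By Lemma \ref{hull}(2), $\widehat E$ has height at most $O(1/N)$.

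We use the comparison once more. If $x\in\widehat E$ has height $\geq-5s/2$, then $\Theta^{-1}(x)$ is defined and $o(1)$-close to $\Phi(L_1^{\leq s/2})$. So $\beta^{-1}\circ(\Phi^*)^{-1}\circ\Theta^{-1}$ is defined near $x$. If $x$ has height $\leq-3s/2$, then likewise $\alpha^{-1}\circ\Phi^{-1}$ is defined near $x$. The two maps agree at intermediate heights. They form a holomorphic right inverse of $\Phi'$ near $\widehat E$, which sends $E$ onto the $\Oh$-convex set $A$. By Lemma \ref{hull}(1) it sends $\widehat E$ into $A$. Hence $\widehat E=E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
We may assume that the face is not empty. Choose $\eta_0>0$ so small that $F$ is admissible on $M=\{\rho\leq\eta_0\}^{\leq\eta_0}$. We write $\kappa=(x,w)$ for $\sigma$ regarded as a tongue on $M$, and start from the configuration $(\sigma,{\rm id},M,e^w)$. Lemma \ref{move} will be applied a finite number of times, and this number does not depend on the errors allowed. So all accumulated errors, in particular the distance of $\Phi$ from the identity on $K$, can be made as small as we wish.

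{\bf 1.} {\sl Shapes.} For $t\in\R$ put
\[
W_t=\{x:r(x,it)\leq\eta_0\},\qquad U_t=\{x:r(x,it)\leq\eta_0/2\}.
\]
Choose a compact interval $I$ such that the face of $L$ lies over $i\Int I$ and $U_t$ has interior points for $t\in I$. Choose $d_0>0$ with $U_t+d_0\B\subset W_t$ for $t\in I$. Let $0<\mu_0<1$ be a small number, which will be fixed in Step 4 in terms of these data only, and put $a=\mu_0d_0/8$.

Let $(\Lambda_t)_{t\in I}$ be a continuous family of convex bodies. A configuration $(\sigma,\Phi,M,e^w)$, where $\kappa=(x,w)$ is a tongue on $M$, has {\sl shape} $(\Lambda_t)$ if
\begin{itemize}
\item[(a)] $w\circ\Phi=\zeta$ near $L^0$;
\item[(b)] $\kappa(\Phi(L^0))\subset\{(x,it):t\in\Int I,\ x\in\Int\Lambda_t\}$;
\item[(c)] for $t\in I$, the fibre of $\kappa(M^0)$ over $it$ lies in $W_t+\frac a{16}\B$, and $(x,it)\in\kappa(\Int M)$ whenever $x+a\B\subset W_t$.
\end{itemize}
The initial configuration has shape $(U_t)$.

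A {\sl polydisc bundle} is a family $\Pi_t=\{x:|p_j(x,it)|<1,\ 1\leq j\leq m\}$, where the $p_j$ are polynomials which are affine in $x$. We require them to form a coordinate system in $x$ for each $t$ in a compact interval containing $I$ and $\Im w(M^0)$. Every continuous family of affine coordinate systems can be approximated by such polynomials.

{\bf 2.} {\sl Suppose that a configuration has shape $(\Lambda_t)$, with $\Lambda_t+3a\B\subset W_t$. Let $(\Pi_t)$ be a polydisc bundle which contains $\kappa(M^0)$ and has fibres of diameter at most $R$ over $I$. Let $0<\delta<1$ and $m\delta R<a$. Then we can pass to a configuration of shape $((1-\delta)\Lambda_t+\delta y(t))$, where $y(t)\in\overline{\Pi}_t$ is continuous.}

For $j=1,\dots,m$ in turn, apply Lemma \ref{move} with $g=p_j\circ\kappa$, $p_0=0$ and $v=\delta\,\de/\de p_j$, the derivative being taken in the coordinates $(p_1,\dots,p_m,w)$. The map $\theta_{\tau-q}$ replaces $p_j$ by $(1-\delta)p_j+\delta\tau$ and fixes the other coordinates. It moves points by at most $\delta R$, so $S\subset\Int M$ by (c).

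With the same $N$, apply Lemma \ref{reslice} to the tongue $\kappa$, with $p=p_j$, $p_0=0$ and $c=1-\delta$. This gives a new tongue $(x,w')$ on $M$, with $e^{Nw'}=g_N$ and $w'=w+O(1/N)$. So (c) persists, and the bundle still contains the face of $M$. By Lemma \ref{move}(2),(5) and \eqref{rel}, we have $w'\circ\Phi'=\omega$ near the new face of $L$. If a point of $\Phi'(A)$ has $\Re w'\geq0$, then it lies in $O$ and satisfies $|g_N|\geq1$. By Lemma \ref{move}(4) it belongs to $\Phi'(A^0)$. Thus we have a configuration satisfying (a).

By Lemma \ref{move}(3) and the compactness of $L^0$, condition (b) holds for the family obtained from $\Lambda_t$ by replacing $p_j$ with $(1-\delta)p_j+\delta e^{iNt}$. After the $m$ moves we obtain the claim.

{\bf 3.} {\sl We can reach a shape $\Lambda_t=c(t)+\mu U_t$ with $\mu_0/2\leq\mu\leq\mu_0$ and $\Lambda_t+\frac34\mu d_0\B\subset W_t$.}

We have no control of the point $y(t)$ in Step 2, but we can choose the polydiscs. Starting from $c=0$ and $\mu=1$, we maintain
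\begin{equation}\label{game}
\operatorname{dist}(c(t),(1-\mu)W_t)\leq a,\qquad t\in I.
\end{equation}
As long as $\mu\geq\mu_0/2$, this implies $\Lambda_t+\frac34\mu d_0\B\subset W_t$ by convexity, and $\frac34\mu d_0\geq3a$.

Let $c^*(t)$ be the point of $(1-\mu)W_t$ nearest to $c(t)$, and put $u=c-c^*$. Since $I$ is an interval, there is a continuous unit vector $\nu(t)$ which equals $u/|u|$ where $|u|\geq a/2$. Complete it to a continuous unitary frame. Let $y^*\in W_t$ maximize $\Re\langle\cdot,\nu\rangle$. Taking large discs in this frame, and approximating, we find a polydisc bundle with
\[
W_t+\tfrac a{16}\overline\B\subset\Pi_t\subset\{x:\Re\langle x-y^*,\nu\rangle<a/8\},\qquad t\in I.
\]
The diameters are bounded by a number $R$ which depends only on $a$ and the sets $W_t$. Outside $I$ we enlarge the discs, before approximating, so that the bundle contains $\kappa(M^0)$.

Step 2 replaces $(c,\mu)$ by $c'=(1-\delta)c+\delta y$ and $\mu'=(1-\delta)\mu$. The point $(1-\delta)c^*+\delta y^*$ belongs to $(1-\mu')W_t$, and its distance from $c'$ is $|(1-\delta)u+\delta(y-y^*)|$. If $|u|\leq a/2$, this is at most $a/2+\delta R$. Otherwise its square is at most
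\[
(1-\delta)^2a^2+\tfrac14\delta a^2+\delta^2R^2.
\]
So \eqref{game} is preserved for a fixed $\delta<1/2$, depending only on $a$, $R$ and $m$. We iterate until $\mu\leq\mu_0$.

{\bf 4.} {\sl If $\mu_0$ is small, there is a polydisc bundle with $\Lambda_t\subset\Pi_t$ and $\overline\Pi_t+a\B\subset W_t$ for $t\in I$.}

There is $r_0>0$ such that, for $t\in I$, each point of $\de W_t$ is touched from inside by a ball of radius $2r_0$. Choose $x_0(t)\in\Lambda_t$ continuously. Let $\nu(t)$ be a continuous unit vector which, whenever $x_0(t)$ is within $r_0$ of $\de W_t$, is the outer normal at the nearest boundary point. As in Step 3, there is a polydisc bundle $\Pi_t\supset\Lambda_t$, of diameter $O(\mu)$, on which $\Re\langle\cdot,\nu\rangle$ exceeds its maximum on $\Lambda_t$ by less than $\mu d_0/4$. Recall that $a\leq\mu d_0/4$.

If $x_0(t)$ is farther than $r_0$ from the boundary, the inclusion is clear for small $\mu$. Otherwise $\overline\Pi_t+a\B$ lies within $O(\mu)$ of the normal line, at depth between $\mu d_0/4$ and $r_0+O(\mu)$ below the tangent hyperplane. For small $\mu$ it is then contained in the inner ball. The implied constants do not depend on $\mu_0$, and this fixes $\mu_0$.

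{\bf 5.} {\sl New coordinates.} Let $p_1,\dots,p_m$ define the bundle of Step 4. Choose $s>0$ so small that $(p_1,\dots,p_m,w)$ are coordinates near $M^{[-s,s]}$, and $|p_j|<1$ on $\Phi(L^{\leq0})\cap M^{\geq-s}$. From now on $x_j$ denotes $p_je^{Cw}$, where $C>0$ is so large that $|x_j|<1/2$ on $M^{[-s,-s/2]}$. We consider these functions only where $\Re w>-s$.

For small $\eta>0$, let $M_\eta$ be obtained from $M^{\leq\eta}$ by deleting the points where some $|x_j|>e^\eta$. Each $x_j$ is a gauge on $M^{\leq\eta}$, so $M_\eta$ is $\Oh$-convex. Its interior contains $\Phi(L^{\leq0})$ and, by (c), the set $\overline\D^m\times iI$ in the new coordinates. The functions
\[
h_j=e^wx_1\cdots x_j,\qquad0\leq j\leq m,
\]
are gauges on $M_\eta$, because $|h_j|\leq e^{\Re w+m\eta}$ there. As $\eta\to0$, the face of $M_\eta$ for $h_m$ is eventually contained in any given neighborhood of
\[
T=M\cap\{\Re w=0,\ |x_1|=\dots=|x_m|=1\}.
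\]

The compact set $T$ lies in a totally real manifold of dimension $n$. Write $F=(f,\xi)$. The condition $d\xi\in\C\,dh_m$ has real codimension $2n-2>n$. Embed $X$ in a Euclidean space and add to $\xi$ a small generic linear function. By Sard's theorem and Lemma \ref{adm}, we may then assume that $d\xi\wedge dh_m\neq0$ on $T$, while $F$ is still admissible on $M$. By Cartan's Theorem B there is a holomorphic vector field $v_0$ on a Stein neighborhood of $T$ with
\[
v_0\xi=1,\qquad v_0h_m=0.
\]
Fix $\eta$ so that $v_0$ is defined near the face of $M_\eta$ for $h_m$. Then fix $\ep_0>0$ and a neighborhood $T'$ of $T\cap\{w\in iI\}$ which remains in $\Int M_\eta$ under the flow of $\ep_0v_0$ for complex times $|\lambda|\leq2$.

{\bf 6.} {\sl There is a configuration $(\sigma,\Phi,M_\eta,h_m)$ such that $\Phi(L^0)\subset T'$ and the oscillation of $\xi\circ\Phi$ on each leaf of $L^0$ is less than $\ep_0/2$.}

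We construct configurations $(\sigma,\Phi,M_\eta,h_j)$ for $j=0,\dots,m$ with two properties. First, $|x_k|<1$ on $\Phi(L^{\leq0})$ for $k>j$. Second, up to arbitrarily small errors, the functions $w,x_1,\dots,x_j$ are constant on the image of each leaf of $L^0$, with $w\in iI$ and $|x_1|=\dots=|x_j|=1$. The present configuration has these properties for $j=0$.

To pass from $j$ to $j+1$, apply Lemma \ref{move} with
\[
g=h_{j+1},\qquad v=h_j^{-1}\frac{\de}{\de x_{j+1}},\qquad\delta=1,\qquad p_0=0.
\]
On $L^0$ we have $|q|=|x_{j+1}\circ\Phi|<1$. The map $\theta_{\tau-q}$ replaces $x_{j+1}$ by $\tau/h_j$ and fixes the other coordinates. So $S$ is close to $\overline\D^m\times iI$, and lies in $\Int M_\eta$. Take $(z',N\omega)$ as the new tongue. Since $|h_{j+1}|<1$ on $\Phi(L^{\leq0})$, Lemma \ref{move}(1),(2),(4) show that we get a configuration with gauge $h_{j+1}$. The first property follows from Lemma \ref{move}(4), and the second from Lemma \ref{move}(3). For $j=m$ we obtain the claim.

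{\bf 7.} {\sl Conclusion.} Put $g=\xi/\ep_0$ and $v=\ep_0v_0$. By Step 6, a partition of unity on $i\R$ and the Weierstrass theorem, there is a polynomial $p_0$ with $|g\circ\Phi-p_0\circ\zeta|<1$ on $L^0$. Apply Lemma \ref{move} with $\delta=1$, and put $F'=F\circ\Phi'$. This map is admissible by Lemma \ref{adm}(2). Near the new face its last component is $\psi\circ\omega$, where
\[
\psi(\omega)=\ep_0\,(p_0(\omega)+e^{N\omega}).
\]
The set $\omega(L^{\geq0})$ lies in $\{\Re\omega\geq0\}$ and is bounded independently of $N$. So $\psi$ has no critical point there for large $N$.
\end{proof}

\section{From flat faces to admissible extensions}

\begin{proposition}\label{fibre}
Let $\sigma=(z,\zeta)$ be a convex tongue on $L=\{\rho\leq0\}$, let $K\subset L^{<0}$ be compact, and let $F=(f,\xi)$ be admissible on $L^{\leq0}$. Suppose that $\xi=\psi\circ\zeta$ near $L^0$, where $\psi$ is entire and has no critical point on $\zeta(L^{\geq0})$. Then $F$ is a uniform limit on $K$ of maps admissible on $L$.
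\end{proposition}

The proof uses the following lemma, which carries the leaves away from the rest of their slices within a thin strip of parameters.

\begin{lemma}\label{far}
Let $J\subset i\R$ be a finite union of disjoint compact segments. Let $E\subset R\B\times J$ be a compact set with convex fibres, whose relative interior contains the graph of a continuous map $c:J\to\C^m$. Let $\Gamma$ be a fibred embedding near $E$ and let $P$ be a compact set, with $P\cup\Gamma(E)\subset R\B\times\C$. Suppose that, for $\zeta\in J$, the sets $P_\zeta$ and $\Gamma_\zeta(E_\zeta)$ are disjoint and have polynomially convex union.

Then there are an affine automorphism $\ell$ of $\C^m$ with $\ell(R\overline\B)\cap R\overline\B=\emptyset$, and neighborhoods $J'\subset\C$ of $J$ and $E'\subset\C^n$ of $E$, with the following property. Let $Q_1,Q_2\subset J'$ be disjoint, each a finite union of disjoint closed rectangles. Then there is a fibred embedding $H$ of $\C^m\times J'$ such that
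\begin{enumerate}
\item $H_\zeta$ is as close as we wish to $\Gamma_\zeta$ on the part of $E'$ over $Q_1$, and to $\ell$ on the part over $Q_2$;
\item if $\zeta\in J'$, $Z\subset P_\zeta$ is polynomially convex and $C\subset\C^m$ is compact and convex, then $Z$ and $H_\zeta(C)$ are disjoint and have polynomially convex union.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1.} {\sl A basin.} Let $B'$ be a closed ball disjoint from $R\overline\B$. The union of the two balls is polynomially convex. By the Anders\'en--Lempert theorem \cite{FR}, there is an automorphism $T$ of $\C^m$ which is close, near each ball, to the contraction by $1/2$ about its center. It has an attracting fixed point whose basin $\Omega$ contains $B'$ and misses $R\overline\B$. There is a biholomorphism $\phi:\Omega\to\C^m$ \cite{RR}.

If $Z\subset R\overline\B$ and $C\subset\C^m$ are polynomially convex, then so is $Z\cup\phi^{-1}(C)$. Indeed, for large $k$ its hull lies in the disjoint union of $T^{-k}(R\overline\B)$ and $T^{-k}(B')\subset\Omega$, and Lemma \ref{hull}(1) applies.

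Choose a closed ball $B''\subset\Int B'$, a point $x_1\in\Int B'\setminus B''$, and $\ell$ with $\ell(R\overline\B)\subset\Int B''$. Put $Z_\zeta=P_\zeta\cup B''$. We may assume that $c$ is a polynomial.

{\bf 2.} {\sl Over $J$, the map $\zeta\mapsto\Gamma_\zeta(c(\zeta))$ is homotopic to the constant $x_1$ through maps whose value at $\zeta$ avoids $Z_\zeta$.} The complement of a polynomially convex compact set in $\C^m$, $m\geq2$, is connected and simply connected \cite{F1}. Subdivide $J$ finely. For each vertex $\zeta_j$ there is then a polynomially convex set $Z^j$ which, for all $\zeta$ in the adjacent intervals, contains $Z_\zeta$ and misses $\Gamma_\zeta(c(\zeta))$ and $x_1$. Over $\zeta_j$, join the two points outside $Z^j$. Over $[\zeta_j,\zeta_{j+1}]$, fill in the resulting loop outside the polynomially convex set $Z^j\cap Z^{j+1}$.

{\bf 3.} {\sl Moving $\Gamma(E)$ into the basin.} Keep the sets $Z_\zeta$, $\zeta\in J$, fixed. Shrink $\Gamma_\zeta(E_\zeta)$ through the sets $\Gamma_\zeta(c+t(E_\zeta-c))$ until it is very small. Then translate it along a polynomial approximation of the homotopy of Step 2. During the shrinking, the union with $Z_\zeta$ is polynomially convex by Lemma \ref{hull}(1). During the translation, its hull is close to the union of $Z_\zeta$ and a point, so it is again polynomially convex. By Lemma \ref{hull}(4) and Theorem \ref{AL} there is a fibred automorphism $\Xi$ with
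\[
\Xi_\zeta(P_\zeta)\subset R\B,\qquad\Xi_\zeta\big(B''\cup\Gamma_\zeta(E_\zeta)\big)\subset\Int B',\qquad\zeta\in J.
\]
The first inclusion persists on a neighborhood $J'$ of $J$.

{\bf 4.} {\sl Interpolation in the basin.} The maps $\phi\circ\Xi_\zeta\circ\Gamma_\zeta$ and $\phi\circ\Xi_\zeta\circ\ell$ define fibred embeddings near $E$ which send $E$ to polynomially convex sets. Each is joined to the identity by an isotopy as in Theorem \ref{AL}. Namely, rescale about $c(\zeta)$ to reach a family of affine maps, contract each segment of parameters to a point, and use the connectedness of the affine group. So both are limits of fibred automorphisms on a neighborhood $E'$ of $E$.

Take one approximating automorphism for each. By the same formulas they are isotopic to the identity through fibred automorphisms. Theorem \ref{AL}, applied to the product of a large ball with $Q_1\cup Q_2$, gives a fibred automorphism $A$ close to the first over $Q_1$ and to the second over $Q_2$. Put $H_\zeta=\Xi_\zeta^{-1}\circ\phi^{-1}\circ A_\zeta$. Then (1) is clear, and (2) follows from Step 1.
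\end{proof}

\begin{proof}[Proof of Proposition \ref{fibre}]
Extend $\xi$ by $\psi\circ\zeta$. It is then a function without critical points near $L$, and it will not be changed. Choose $s>0$ so small that $K\subset L^{<-s}$, and that $\xi=\psi\circ\zeta$ near $L^{\geq-s}$.

{\bf 1.} {\sl Reduction to a small piece of the $\zeta$-plane.} Choose a large closed disc $D_0\subset\{\Re\zeta\leq-s/4\}$ whose interior contains $\zeta(L^{[-s,-s/2]})$. For a compact convex set $Q\supset D_0$, let $L(Q)$ be obtained from $L$ by deleting the points of $L^{\geq-s}$ with $\zeta\notin Q$. It is $\Oh$-convex by Lemma \ref{hull}(2).

Start with a disc concentric with $D_0$ which contains $\zeta(L^{\geq-s})$. By finitely many straight cuts, each removing a piece of arbitrarily small diameter, we reduce it to a convex set between $D_0$ and $\{\Re\zeta\leq0\}$. For this one cuts along many tangents to each of a finite sequence of closely spaced concentric circles. It suffices to undo one cut.

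After an affine change of $\zeta$, we may thus assume that $F$ is admissible on $L(Q\cap\{\Re\zeta\leq0\})$, and we must approximate it by maps admissible on $L(Q)$ with last component $\xi$. Cuts which do not change $L(Q)$ can be ignored. So $Q\cap\{\Re\zeta\geq0\}$ lies in the interior of a small closed disc $\Delta$ near which $\psi$ is injective. We call the part of the tongue over $\Delta$ the {\sl sheet}. It is disjoint from $K$.

{\bf 2.} {\sl Three models.} For small $\ep>0$ and $0\leq j\leq4$, define $L_j$ in the same way as $L(Q)$, using $\{\rho\leq j\ep\}$ and $Q+j\ep\overline\D$. By Lemma \ref{adm}, $F$ is admissible on the set obtained from $L_4$ by deleting the points of the sheet with $\Re\zeta>4\ep$. The sheet is open and closed in $L_4\cap\xi^{-1}(\psi(\Delta))$. Hence
\[
P=\{(f(y),\zeta):\zeta\in\Delta,\ y\in L_4\hbox{ not in the sheet},\ \xi(y)=\psi(\zeta)\}
\]
is compact, and its fibres are polynomially convex.

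Choose a finite union $J$ of segments which is a neighborhood, in $i\R$, of the values of $\zeta$ in $i\R$ taken on the sheet of $L_3$. We take it so small that the leaves of $L_4$ over $J$ have interior points. Let $E$ be the image under $\sigma$ of these leaves, let $c(\zeta)$ minimize $r(\cdot,\zeta)$, and let $\Gamma_\zeta(z)=f(\sigma^{-1}(z,\zeta))$. Apply Lemma \ref{far}, with $R$ so large that also $|z|<R$ on the sheet of $L_4$. For small $\eta>0$ take $Q_1=J+[-\eta,2\eta]$ and $Q_2=J+[3\eta,6\eta]$. The part of the sheet of $L_3$ where $-\eta\leq\Re\zeta\leq6\eta$ then lies in $\sigma^{-1}(E')$. On the sheet consider the three maps
\[
\begin{array}{ll}
F&\hbox{for }\Re\zeta\leq\eta,\\
(H_\zeta(z),\xi)&\hbox{for }0\leq\Re\zeta\leq5\eta,\\
(\ell(z),\xi)&\hbox{for }\Re\zeta\geq4\eta.
\end{array}
\]
Off the sheet we always use $F$. A fibre of $\xi$ contains at most one leaf of the sheet. By Lemma \ref{far}, each of these models maps the corresponding fibres of $\xi$ in $L_j$, $j\leq3$, injectively onto polynomially convex sets.

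{\bf 3.} {\sl Gluing.} Let $B$ be the part of the sheet of $L_2$ where $0\leq\Re\zeta\leq5\eta$. Let $A$ be $L_2$ minus the part of the sheet where $\eta<\Re\zeta<4\eta$. The first and third models define a map $F_A$ near $A$, and the second defines $F_B$ near $B$. On a fixed neighborhood of $A\cap B$, the map $F_B^{-1}\circ F_A$ preserves $\xi$ and is as close to the identity as we wish. By Theorem \ref{split}, $F_A\circ\alpha$ and $F_B\circ\beta$ glue to a map $F'$ near $L_2$, where $\alpha$ and $\beta$ preserve $\xi$ and are close to the identity.

Since $\alpha$ and $\beta$ take points of $L_2$ into $L_3$, Step 2 shows that $F'$ is injective on $L_2$. Each slice of $F'(L_0)$ lies in the image, under one of the models, of a fibre of $\xi$ in $L_1$. This image is polynomially convex and is contained in $F'(\Int L_2)$. By Lemma \ref{hull}(1), $F'$ is admissible on $L_0=L(Q)$. It is close to $F$ on $K$.
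\end{proof}

\begin{corollary}\label{noncrit}
Let $\rho$ be a smooth strongly plurisubharmonic exhaustion of $X$ without critical values in $[a,b]$. Every map admissible on $K=\{\rho\leq a\}$ is a uniform limit on $K$ of maps admissible on $\{\rho\leq b\}$.
\end{corollary}

\begin{proof}
Let $c$ be the supremum of the levels up to which the approximation is possible. Then $c>a$ by Lemma \ref{adm}. Suppose that $c\leq b$. Near each point of $\{\rho=c\}$ there are coordinates in which $\rho$ is strongly convex. So there are caps $(z_j,\zeta_j)$, $1\leq j\leq k$, on $\{\rho\leq c\}$, defined away from $K$, such that the sets $\{\Re\zeta_j>0\}$ cover $\{\rho=c\}$. Choose smooth $\chi_j\geq0$ supported in these sets, with sum $1$ near $\{\rho=c\}$, and put
\[
L_j=\{\rho-c+\ep-2\ep(\chi_1+\dots+\chi_j)\leq0\}.
\]
For small $\ep$ we have $L_0=\{\rho\leq c-\ep\}$ and $L_k=\{\rho\leq c+\ep\}$. Moreover the $j$-th chart is a cap on $L_j$, and $L_j^{\leq0}\subset L_{j-1}$. Propositions \ref{flat} and \ref{fibre} take us from $L_{j-1}$ to $L_j$. This contradicts the choice of $c$.
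\end{proof}

\section{From formal embeddings to holomorphic embeddings}

Fix a strongly plurisubharmonic Morse exhaustion $\rho$ of $X$ with at most one critical point on each level, in quadratic normal form near each of them \cite[Chapter 3]{F3}. Formal embeddings of a compact set are understood to be defined near it.

\begin{proposition}\label{crit}
Let $a<b$ be regular values of $\rho$ and let $\fe$ be a formal embedding of $\{\rho\leq b\}$. Let $F$ be admissible on $\{\rho\leq a\}$ and formally isotopic to $\fe$ there. Then $F$ is a uniform limit on $\{\rho\leq a\}$ of maps which are admissible on $\{\rho\leq b\}$ and formally isotopic to $\fe$.
\end{proposition}

To cross a critical level we attach a totally real disc, and we have to make its slices polynomially convex.

\begin{lemma}\label{generic}
Let $P\subset\C^n$ be slice convex, let $E\subset\R^k$ be a closed ball with $k\leq n$, and let $\phi=(f,\xi)$ be a smooth totally real embedding of a neighborhood of $E$ into $\C^n$. Let $\Omega$ be an open neighborhood of $P\cup\phi(E)$. After an arbitrarily $C^2$-small perturbation of $\phi$, we have $(P\cup\phi(E))^\wedge\subset\Omega$.
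\end{lemma}

\begin{proof}
{\bf 1.} {\sl Reduction to small cubes.} First make $\xi:\R^k\to\C$ a generic polynomial. Its fibres then have dimension at most $n-2=m-1$. This is clear for $k<n$. For $k=n$ it holds because the critical set has dimension at most $1\leq n-2$. From now on only $f$ is perturbed. Take a finite semialgebraic stratification of $E$ such that $\xi$ has constant rank on each stratum.

Near a point of a stratum there are coordinates $(u,y)\in\R^l\times\R^d$ on the stratum, with $d\leq m-1$, in which $\xi$ is an injective function of $u$ alone. Since $\phi$ is totally real, we can choose linear coordinates in $\C^m$ so that $(u,f')$ is a totally real embedding into $\C^{l+d}$, where $f'=(f_1,\dots,f_d)$. On a small closed cube $Z$ this is, up to a complex affine map, a Lipschitz-small perturbation of the inclusion. Hence the polynomials in $(u,f')$ are $C^2$-dense in $C^\infty(Z)$ \cite{HW,RS}, and this remains true after $C^1$-small perturbations of $f$.

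It suffices to prove the lemma with such a cube $Z$ in place of $E$. Indeed, we can then replace $P$ by a slice convex compact neighborhood of $(P\cup\phi(Z))^\wedge$ in $\Omega$, and continue with smaller perturbations. We treat the strata in order of increasing dimension. At each stage, the part of the stratum which is not yet mapped into $\Int P$ is compact, and is covered by finitely many cubes.

{\bf 2.} {\sl Let $y_0\in Z$ with $\phi(y_0)\notin P$, and let $\chi$ be a smooth function on $Z$ supported close enough to $y_0$. Given $\ep>0$, after an arbitrarily small perturbation of $f$ there is a function $Q(z,b)$, polynomial in $z$ with coefficients continuous in $b$, such that $|Q|<\ep$ on $P$ and $|Q\circ\phi-\chi|<\ep$ on $Z$.}

Since $P$ is slice convex, there is a function $h(z,b)$ of this kind with $|h|<1/2$ on $P$ and $|h|>2$ near $\phi(y_0)$. We require the latter inequality on the image of the support of $\chi$. By Step 1 we may arrange that $f_m=p(u,f')$ on $Z$, for a polynomial $p$. Now replace $f_m$ on $Z$ by
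\[
f_m+\chi\cdot(h\circ\phi)^{-N}.
\]
This perturbation is exponentially small in $C^2$, and extends to a small perturbation near $E$. Write $u=u(b)$ on $\xi(Z)$, extend this function continuously to $\C$, and put $Q=h^N(z_m-p(u(b),z'))$. As $N\to\infty$, $Q$ tends to $0$ on $P$. On the perturbed cube it tends to $\chi$, because the perturbation multiplies $h^N$ by a factor tending to $1$ on the support of $\chi$.

{\bf 3.} {\sl Conclusion.} Choose $\ep_0>0$ such that $\Omega$ contains all closed $\ep_0$-balls centered on $\phi(Z)$, and also $P_0^\wedge$, where $P_0$ is the closed $\ep_0$-neighborhood of $P$. Choose finitely many real functions $\chi_j$ as in Step 2, without common zeros on $Z\setminus\phi^{-1}(\Int P_0)$, such that $\phi$ maps the support of each into one of those balls. We regard them as functions on $P\cup\phi(Z)$, equal to $0$ on $P$.

Repeated use of Step 2 gives perturbations $\phi_\nu\to\phi$ for which all the $\chi_j$ are approximated with error less than $1/\nu$. Suppose that there are points $x_\nu\in(P\cup\phi_\nu(Z))^\wedge\setminus\Omega$ for all $\nu$. Each has a representing probability measure $\mu_\nu$ on the corresponding slice, and $\int Q^2d\mu_\nu=(\int Q\,d\mu_\nu)^2$ for the functions $Q$ of Step 2. Passing to a subsequence, we obtain a point $x\notin\Omega$ with a representing measure $\mu$ on a slice of $P\cup\phi(Z)$, for which every $\chi_j$ has variance zero.

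So each $\chi_j$ is constant on the support of $\mu$. If one of these constants is not zero, $x$ lies in one of the balls. Otherwise $x\in P_0^\wedge$. In both cases $x\in\Omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
Suppose first that $[a,b]$ contains no critical value. Apply Corollary \ref{noncrit}, starting from a slightly higher level so that the approximation holds in $C^1$. The formal isotopy class is preserved, because the gradient flow isotopes the larger sublevel set into the smaller one.

It remains to cross one critical level, say $\rho=0$. By \cite[Lemma 6.7]{F2} (see also \cite[Section 3.11]{F3}), for small $c>0$ there are a totally real disc $E$ attached to $\{\rho\leq-c\}$, a number $0<t_0<c$, and a smooth strongly plurisubharmonic function $u$ without critical values in $(0,2c]$, such that
\begin{gather*}
\{\rho\leq-c\}\cup E\subset\{u\leq0\}\subset K\cup E,\qquad K=\{\rho\leq-t_0\},\\
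\{\rho\leq c\}\subset\{u\leq2c\}\Subset\{\rho<3c\}.
\end{gather*}
The dimension of $E$ is the index, which is at most $n$, and $E\cap K$ is a collar of $\de E$. For index $0$, $E$ is the critical point and the statement is trivial. Modifying $u$ outside $\{u\leq2c\}$, we may assume that it is an exhaustion of $X$. By the first case we may assume that $F$ is admissible on $K$.

{\bf 1.} {\sl Extension to a neighborhood of $K\cup E$.} Write $\fe=(\phi,A_t)$. By isotopy and homotopy extension, we may assume that $\phi=F$ and $A_t=dF$ near $K$. The homotopy $A_t|_{TE}$ joins $d\phi|_{TE}$ to a totally real monomorphism. We use Gromov's $h$-principle for totally real embeddings, in its relative form (\cite[Section 19.4]{EM}, \cite[Chapter 7]{CE}). It says that such a homotopy is realized, up to deformation through homotopies of the same kind, by a $C^0$-small isotopy to a totally real embedding, fixed near $K\cap E$.

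By isotopy extension and homotopy lifting, we may thus assume that $\phi|_E$ is totally real and $A_t|_{TE}=d\phi|_{TE}$ for all $t$. Then $A_t$ is a homotopy of normal framings of $\phi(E)$. The corresponding isotopy of tubular neighborhoods makes $d\phi$ complex linear, and the homotopy constant, along $E$.

By Mergelyan's theorem for such handlebodies \cite[Section 3.8]{F3}, $\phi$ can be approximated by holomorphic maps, uniformly near $K$ and together with its differential along $E$. We obtain an embedding, again called $F$, of an open neighborhood $O$ of $K\cup E$. It is admissible on $K$ and formally isotopic to $\fe$ on $O$.

{\bf 2.} {\sl Restoring admissibility.} Let $K'\subset O$ be a neighborhood of $K$ on which $F$ is admissible. Let $E_0\subset E\setminus K$ be a closed ball with $\overline{E\setminus E_0}\subset\Int K'$. Apply Lemma \ref{generic} to $F|_{E_0}$, with $P=F(K')$ and $\Omega=F(O)$. The perturbed map can be written as $F\circ\theta$, where $\theta$ is a $C^2$-small diffeomorphism of $X$ with compact support in $O\setminus K$.

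The function $u'=u\circ\theta^{-1}$ is a strongly plurisubharmonic exhaustion with the same critical values as $u$. The set $F(\{u'\leq0\})$ lies in $P\cup F(\theta(E_0))$, so the hulls of its slices lie in $F(O)$. By Lemmas \ref{hull}(1) and \ref{adm}, $F$ is admissible on $\{u'\leq\ep\}$ for small $\ep>0$. The first case, applied to $u'$, now takes us to $\{u'\leq2c\}$, which contains $\{\rho\leq c/2\}$.
\end{proof}

\begin{corollary}\label{limit}
Let $K_1\Subset K_2\Subset\cdots$ be regular sublevel sets of $\rho$ which exhaust $X$. Suppose that there are formal embeddings $\fe_j$ of $K_j$ such that $\fe_{j+1}|_{K_j}$ is formally isotopic to $\fe_j$. Then there is an embedding $F:X\to\C^n$ which is admissible on every $K_j$.
\end{corollary}

\begin{proof}
Starting from the empty set, Proposition \ref{crit} gives maps $F_j$, admissible on $K_j$ and formally isotopic to $\fe_j$, with $F_{j+1}$ as close as we wish to $F_j$ on $K_j$. By Lemma \ref{adm}(1), every holomorphic map close enough to $F_j$ on $\Int K_j$ is admissible on $K_{j-1}$. If the errors decrease fast enough, the limit therefore exists and is admissible, in particular injective, on every $K_j$.
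\end{proof}

\begin{proof}[Proof of Theorem \ref{unif}]
The condition is clearly necessary. For the converse, apply Corollary \ref{limit} to the restrictions of a formal embedding of $X$. Every slice of $F(X)$ is exhausted by polynomially convex compact sets, and so is Runge.
\end{proof}

\begin{proof}[Proof of Corollary \ref{contr}]
Each regular sublevel set of $\rho$ is a handlebody with a spine of dimension at most $n$, hence of codimension at least $3$. By general position its complement is simply connected. So $X$ is simply connected at infinity, and by Stallings' theorem \cite{St} there is a diffeomorphism $X\to\C^n$, which we may take orientation preserving. Since $X$ is contractible, its differential is homotopic to a complex trivialization of $TX$. Now apply Theorem \ref{unif}.
\end{proof}

\section{From Herglotz vector fields to Loewner chains in $\C^n$}\label{secloew}

\begin{proof}[Proof of Theorem \ref{main}]
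A complete hyperbolic domain of $\C^n$ is pseudoconvex. So in either case $D$ is Stein and has a formal embedding $\fe$. By \cite{BCM,AB}, $G$ generates an evolution family $(\varphi_{s,t})$, whose elements are univalent and depend continuously on $(s,t)$. By \cite{ABHK} there are a complex $n$-manifold $X$ and a Loewner chain $(\iota_t:D\to X)$ of order $d$ which solves \eqref{PDE}, with
\[
\iota_s=\iota_t\circ\varphi_{s,t},\qquad X=\bigcup_{t\geq0}\iota_t(D).
\]

{\bf 1.} {\sl $X$ is Stein.} This is known (compare \cite{ABW,Ha}), and we include the short argument. Let $E\subset D$ be $\Oh(D)$-convex and let $s\leq t$. Choose an $\Oh(D)$-convex set $M$ containing all $\varphi_{s,u}(E)$, $s\leq u\leq t$. By continuity, $M\subset\varphi_{u,u'}(D)$ whenever $s\leq u\leq u'\leq t$ and $u'-u$ is small enough. For such $u,u'$, Lemma \ref{hull}(1) shows that $\varphi_{s,u'}(E)$ is $\Oh(D)$-convex if $\varphi_{s,u}(E)$ is. After finitely many steps, $\varphi_{s,t}(E)$ is $\Oh(D)$-convex. Thus each of the Stein manifolds $\iota_s(D)$ is Runge in the later ones, and their union is Stein.

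{\bf 2.} {\sl $X$ is biholomorphic to a domain in $\C^n$.} Take an exhaustion $(K_j)$ of $X$ as in Corollary \ref{limit}, and increasing times $t_j$ with $K_j\subset\iota_{t_j}(D)$. Put $\fe_j=\fe\circ\iota_{t_j}^{-1}$. The path
\[
\fe\circ\varphi_{t_j,t}\circ\iota_{t_j}^{-1},\qquad t_j\leq t\leq t_{j+1},
\]
is a formal isotopy from $\fe_j$ to $\fe_{j+1}|_{K_j}$. Corollary \ref{limit} gives an embedding $F:X\to\C^n$.

The maps $f_t=F\circ\iota_t$ form the required Loewner chain.
\end{proof}

\begin{remark}
The hypothesis $n\geq3$ was used in Step 5 of the proof of Proposition \ref{flat}, in Lemma \ref{generic} and, most importantly, in Lemma \ref{far}, where the slices must contain Fatou--Bieberbach domains. For $n=1$ the statements follow from Koebe's uniformization theorem. Thus $n=2$ is the only dimension in which the problem stated in \cite{ABW} remains open.
\end{remark}

\end{document}
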